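# Stationary graphs of elliptic integrands can be singular everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $m,n\ge2$ with $m+n\ge5$ we construct a smooth strongly polyconvex energy with a Lipschitz, nowhere $C^1$ map $u:\Omega\subset\mathbb R^m\to\mathbb R^n$ that is critical for both outer and inner variations. We also construct a smooth uniformly convex norm on $\Lambda_m\mathbb R^{m+n}$ for which Allard's regularity theorem and the constancy theorem both fail for Lipschitz graphs.

## 1. Introduction

Let $\mathbb M=\mathbb R^{n\times m}$. A Lipschitz map $u:\Omega\subset\mathbb R^m\to\mathbb R^n$ is *stationary* for $\int f(\nabla u)$ if it is critical for outer and inner variations, that is, if
$$
\operatorname{div} f'(\nabla u)=0,\qquad \operatorname{div}\big(\nabla u^Tf'(\nabla u)-f(\nabla u)I\big)=0 \tag{1}
$$
in distributions, with the divergence taken row by row. The integrand $f$ is *strongly polyconvex* if $f(X)-\kappa|X|^2$ is a convex function of the minors of $X$ for some $\kappa>0$.

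The geometric counterpart is the energy $\int\Psi(\vec T)\,\theta\,d\mathcal H^m$ of a rectifiable varifold or current, where $\Psi$ is a norm on $\Lambda_m\mathbb R^{m+n}$. We call $\Psi$ *uniformly convex* if $\Psi-\kappa|\cdot|$ is convex for some $\kappa>0$. Such an integrand is positive and even. It satisfies Almgren's uniform ellipticity condition for rectifiable currents [Fe, 5.1.2], which is the ellipticity condition used in [HT].

Minimizers of these energies are partially regular [Alm, Fe, Ev]. For the area, Allard [All72] proved that stationary integral varifolds are regular near points of density one. Whether such results hold for stationary points of general polyconvex or elliptic energies is the problem behind [DDKT] and [HT].

### Previous results

* If only the first equation in (1) is imposed, there are nowhere $C^1$ Lipschitz solutions. This is due to Müller and Šverák [MS] for quasiconvex $f$, and to Székelyhidi [Sz] for polyconvex $f$.
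* De Lellis, De Philippis, Kirchheim and Tione [DDKT] proved that the $T_N$ configurations behind those examples do not exist for the full system (1). They saw this as an indication that Allard's theorem might extend to general elliptic integrands.
* Hirsch and Tione [HT] extended that obstruction to graphs with multiplicity, for nonnegative integrands. They also found an irregular stationary graph. It has nonconstant multiplicity, and its integrand changes sign and does not define an energy on varifolds.
* Positive results need additional hypotheses. Allard [All86] treated codimension one. De Rosa and Tione [DT] proved partial regularity of Lipschitz graphs under a strengthening of the atomic condition of [DDG]. De Rosa, Firester and Tsiamis [DFT] recently proved an Allard theorem in all codimensions under the quadratic exposed condition. Guerra and Tione [GT] treated conformally invariant, frame-indifferent integrands in the plane; their §1.1 surveys the general problem.
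* Jakimiuk, Kolasiński and Leśniak [JKL] showed that strict polyconvexity does not imply the atomic condition. Thus the positive theory does not cover all uniformly convex norms.

### New results

We show that the general problem has a negative answer. In the following statements $m,n\ge2$, $m+n\ge5$, and $\Omega\subset\mathbb R^m$ is any nonempty bounded open set. The integrands do not depend on $\Omega$.

**Theorem A.** *There are a smooth, positive, strongly polyconvex $f:\mathbb M\to\mathbb R$ with bounded second derivatives, matrices $X_1,\dots,X_N$, and a Lipschitz solution $u:\Omega\to\mathbb R^n$ of (1), such that $\nabla u\in\{X_1,\dots,X_N\}$ a.e. and $u$ is not $C^1$ on any nonempty open set.*

**Theorem B.** *There is a uniformly convex norm $\Psi$ on $\Lambda_m\mathbb R^{m+n}$, smooth away from the origin, with the following properties.*

1. *Some Lipschitz graph over $\Omega$, taken with multiplicity one, is $\Psi$-stationary in $\Omega\times\mathbb R^n$ and is not a $C^1$ submanifold near any of its points.*
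2. *Some Lipschitz graph over $\Omega$ carries a $\Psi$-stationary integral varifold whose multiplicity is bounded, positive, and not a.e. constant on any nonempty relatively open subset of the graph.*

**Theorem C.** *If $m+n=5$, such maps and varifolds also exist for every integrand sufficiently $C^1$-close to $f$ near $X_1,\dots,X_N$, respectively for every norm sufficiently $C^1$-close to $\Psi$ on the unit sphere.*

The graph in B(1) satisfies upper and lower density bounds. At almost every point its mass ratio tends to one and its height and tilt excess tend to zero. Hence no Allard-type $\varepsilon$-regularity theorem holds for $\Psi$. By Theorem C, assuming that the integrand is generic or real analytic does not restore regularity in $\mathbb R^5$.

For $m=1$ or $n=1$, Lipschitz critical points are classically regular. The only remaining case is $m=n=2$, which we do not settle.

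### Idea of the proof

Write $X$ for $\nabla u$ and $Y$ for $f'(\nabla u)$. We keep $X$ very close to a subspace $L\subset\mathbb M$. On $L$ the polyconvexity inequalities do not see the $L^\perp$-component of $Y$, so that component may oscillate with arbitrarily large amplitude.

A small oscillation of $X$ in phase with a large oscillation of this component changes $X^TY$ by an amount of order one. We insert such oscillations between the steps of a $T_N$ configuration, and this removes the obstruction coming from inner variations. The main work is to cancel the oscillations afterwards, so that the process closes up with finitely many gradients.

Choosing the integrand after a finite set of values and derivatives follows [Sz]. Section 3 adapts Kirchheim's stability and Baire category method [Ki]. For $(m,n)=(2,3)$, $L$ is the subspace from Šverák's example [Sv].

## 2. Interpolation of finitely many jets

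Let $\mathcal Q$ be a vector space of quadratic forms on a Euclidean space. On $\mathbb M$ we always take $\mathcal Q$ to be the span of the $2\times2$ minors.

Finitely many jets $(x_j,y_j,c_j)$, each consisting of a point, a gradient and a value, are *compatible* if there are $q_j\in\mathcal Q$ such that
$$
P_j(x):=c_j+y_j\cdot(x-x_j)+q_j(x-x_j)\quad\text{satisfies}\quad P_j(x_i)<c_i\quad(i\ne j).
$$
This is an open condition, and it forces the $x_j$ to be distinct.

Let $\mathcal P$ be the class of smooth functions $\varphi$ for which there are $\kappa>0$ and forms $q_x\in\mathcal Q$ with
$$
\varphi(x+z)\ge\varphi(x)+\nabla\varphi(x)\cdot z+q_x(z)+\kappa|z|^2\qquad\text{for all }x,z. \tag{2}
$$
Jets of $\varphi\in\mathcal P$ at distinct points are compatible. Adding a smooth, compactly supported, sufficiently $C^2$-small function to $\varphi$ keeps it in $\mathcal P$.

**Lemma 1.** *Compatible jets are the jets of some $\varphi\in\mathcal P$ that is bounded below, has bounded Hessian, and has Hessian $\lambda\,\mathrm{Id}$ near each $x_j$, for some $\lambda>0$. On $\mathbb M$ this function is strongly polyconvex.*

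*Proof.* Take $\kappa>0$ small and $\lambda>\kappa$ so large that every $Q_j(z)=(\lambda/2-\kappa)|z|^2-q_j(z)$ is positive definite. Let $\zeta$ be smooth, even and convex, with $\zeta(t)=t^2$ near $0$ and $\sup|\zeta'|$ small. Put
$$
\varphi_j(x)=P_j(x)+\kappa|x-x_j|^2+\zeta\big(Q_j(x-x_j)^{1/2}\big),\qquad \varphi_0(x)=\lambda|x|^2-C.
$$
For suitable $\kappa,\zeta,C$ we have $\varphi_j(x_i)<c_i$ whenever $j\neq i$. All these functions lie in $\mathcal P$. For $j\ge1$, $\varphi_j$ has the required jet at $x_j$ and the required Hessian near $x_j$. Also $\varphi_0-\varphi_j\to\infty$ at infinity.

Let $\mu$ be the maximum function convolved with an even mollifier of small support, and set $\varphi=\mu(\varphi_0,\dots,\varphi_N)$. Then $\varphi=\varphi_j$ near $x_j$ and $\varphi=\varphi_0$ near infinity. The function $\mu$ is convex, and its partial derivatives are nonnegative with sum one. Hence (2) passes to $\varphi$.

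On $\mathbb M$, each $\varphi_j-\kappa|X|^2$ is a convex function of the minors. So is $\varphi-\kappa|X|^2=\mu\big((\varphi_j-\kappa|X|^2)_j\big)$. ∎

Let $T(X)\in\Lambda_m\mathbb R^{m+n}$ be the wedge product of the columns of $\binom IX$. Up to sign, its coordinates are $1$ and the minors of $X$.

**Lemma 2.** *Let $(X_j,Y_j,c_j)$ be compatible jets on $\mathbb M$. After a large common constant is added to the $c_j$, they are jets of $\Psi\circ T$ for some uniformly convex norm $\Psi$ that is smooth away from $0$.*

*Proof.* Add a constant so that $P_j(X_i)>0$ for all $i,j$. Write $P_j=\omega_j\circ T$ with $\omega_j$ linear, and put $T_j=T(X_j)$. The formula
$$
\|\tau\|_j^2=\omega_j(\tau)^2+\varepsilon\operatorname{dist}(\tau,\mathbb RT_j)^2
$$
defines Euclidean norms. For small $\varepsilon$ we have $\|T_i\|_j<c_i=\|T_i\|_i$ when $j\ne i$. Define
$$
\Psi(\tau)=\int\max_j\big(s_j\|\tau\|_j\big)\,\varrho(s)\,ds,
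$$
where $\varrho$ is a smooth probability density with mean $(1,\dots,1)$, supported close to that point.

This is a norm, and the substitution $s_j\mapsto s_j\|\tau\|_j$ shows that it is smooth for $\tau\ne0$. Near $T_j$ it equals $\|\cdot\|_j$, whose differential at $T_j$ is $\omega_j$. Finally, for one small $\kappa>0$, all the functions $s_j\|\cdot\|_j-\kappa|\cdot|$ with $s\in\operatorname{spt}\varrho$ are convex. Hence so is $\Psi-\kappa|\cdot|$. ∎

## 3. A criterion for convex integration

A *state* is a triple $Z=(X,Y,B)\in\mathbb S:=\mathbb M\times\mathbb M\times\mathbb R^{m\times m}$. We consider the linear system
$$
X=\nabla u,\qquad\operatorname{div}Y=0,\qquad\operatorname{div}B=0. \tag{3}
$$
Its wave cone is
$$
\Lambda=\{(p\otimes\xi,D,E):\ p\in\mathbb R^n,\ \xi\ne0,\ D\xi=0,\ E\xi=0\}.
$$
Since $m\ge2$, this cone spans $\mathbb S$.

A *tree* is a finite rooted binary tree labelled by states, in which each nonterminal node $Z$ and its children $Z',Z''$ satisfy
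$$
Z=\vartheta Z'+(1-\vartheta)Z'',\qquad 0<\vartheta<1,\qquad Z'-Z''\in\Lambda.
$$
The *weight* of a terminal node is the product of the coefficients along the path leading to it.

For $S\subset\mathbb S$, let $S^{lc}$ be the set of roots of trees whose terminal nodes all lie in $S$. If $S$ is bounded, so is $S^{lc}$. If $S$ is open, so is $S^{lc}$, because trees can be translated.

**Definition.** A family of states $A_1,\dots,A_N$ is *self-reproducing* if there are a nonempty bounded open set $U\subset\mathbb S$ and finitely many trees such that:

* $U\subset\{\text{roots of these trees}\}^{lc}$;
* the terminal nodes are divided into *returns*, which lie in $U$, and *exits*, which are $A_1,\dots,A_N$;
* every tree has an exit, and every exit has a sibling that is not an exit.

**Proposition 3.** *Let $A_1,\dots,A_N$ be self-reproducing, and let each $A_j'$ be sufficiently close to $A_j$. On every nonempty bounded open set $\Omega$ there is a solution of (3), with $u$ Lipschitz, that takes values in $K'=\{A_1',\dots,A_N'\}$ a.e. and is not a.e. constant on any ball.*

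*Proof.* Consider the vector space of linear maps $\mathcal L\xi=(p\otimes\xi,D(\xi),E(\xi))$ in which each row of $D(\xi)$ and $E(\xi)$ is obtained by applying a skew-symmetric matrix to $\xi$. The elements of $\Lambda$ are exactly the values $\mathcal L\xi$.

A *test field* is a solution of (3) with $u,Y,B$ smooth and compactly supported. For any scalar $\psi\in C_c^\infty$, the field $\mathcal L\nabla\psi$ is a test field.

**Step 1: open cones at the exits.** The midpoint of $(\mathcal L+\varepsilon\mathcal L')(\xi\pm\varepsilon\xi')$ and $(\mathcal L-\varepsilon\mathcal L')(\xi\mp\varepsilon\xi')$ is $\mathcal L\xi\pm\varepsilon^2\mathcal L'\xi'$. Let $\mathcal L'\xi'$ run through a basis of $\mathbb S$. We see that every $R\in\Lambda$ is the average of finitely many $R_1,\dots,R_q\in\Lambda$ that span $\mathbb S$ and are as close to $R$ as we wish.

Number the exits in order of decreasing depth. We choose inductively a point $A_j^\sharp$ between $A_j$ and its parent, and an open ball $U_j$ centred at $A_j^\sharp$. Replacing $A_j$ by $A_j^\sharp$ leaves a tree, with different weights.

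Let $S_j$ be the sibling of $A_j$. All exits below $S_j$ have already been treated. So for some $\rho_j>0$, the ball of radius $3\rho_j$ about $S_j$ lies in the open set $(U\cup U_1\cup\dots\cup U_{j-1})^{lc}$.

For $R=S_j-A_j$, choose $R_1,\dots,R_q$ as above with $|R_i-R|<\rho_j$. Take $\delta>0$ with $q\delta<1/2$ and $\delta\sum|R_i|<\rho_j$. The set
$$
\mathcal C_j=\Big\{\sum_i\delta_iR_i:\ 0<\delta_i<\delta\Big\}
$$
is open and contains $tR$ for small $t>0$. Put $A_j^\sharp=A_j+tR$ for such a $t$, and take $U_j$ compactly contained in $A_j+\mathcal C_j$.

Now suppose that $|A_j'-A_j|<\rho_j$ and $U_j\subset A_j'+\mathcal C_j$ for every $j$. Define the bounded open set
$$
\mathcal O=\Big(U\cup\bigcup_j(A_j'+\mathcal C_j)\Big)^{lc}.
$$

**Step 2: moving mass towards $K'$.** Fix $\varepsilon>0$ and a point $A_j'+\sum\delta_iR_i$ of $A_j'+\mathcal C_j$. Split it along $R_1$, replacing $\delta_1$ either by $1$ or by a very small positive number. The first child has weight at most $\delta$. It lies within $3\rho_j$ of $S_j$, hence in $\mathcal O$.

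Split the second child in the same way along $R_2$, and continue through $R_q$. This gives a tree in $\mathcal O$ with weight at least $1/2$ within distance $\varepsilon$ of $K'$.

Every point of $U$ splits into the given roots. Each of the finitely many modified trees puts positive weight on the points $A_j^\sharp$. Thus every $Z\in\mathcal O$ is the root of a tree in $\mathcal O$ that puts weight at least $\kappa_0$ within distance $\varepsilon$ of $K'$, where $\kappa_0>0$ is independent of $Z$ and $\varepsilon$. Repeating this at the other terminal nodes raises that weight above $1-\varepsilon$.

**Step 3: oscillations.** Put $d=\operatorname{dist}(\cdot,K')$. For $Z\in\mathcal O$ and $\varepsilon>0$ there is a test field $W$ supported in the open unit cube $Q$ such that
$$
Z+W(x)\in\mathcal O\ \text{ for all }x,\qquad\int_Qd(Z+W)<\varepsilon. \tag{4}
$$
Indeed, realize one splitting, with $Z'-Z''=\mathcal L\xi$, by
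$$
W=\mathcal L\nabla\big(\nu^{-1}\chi(x)\,\psi(\nu x\cdot\xi)\big).
$$
Here $0\le\chi\le1$ is a cutoff equal to one on most of $Q$. The function $\psi$ is smooth and periodic, with $\psi'\in[-\vartheta,1-\vartheta]$ equal to an endpoint on most of the period.

For large $\nu$, the field $Z+W$ stays close to the segment $[Z',Z'']\subset\mathcal O$. It equals $Z'$ and $Z''$ on open sets of measure close to $\vartheta$ and $1-\vartheta$. Fill most of these sets with finitely many disjoint cubes and continue down a tree from Step 2. This gives (4).

**Step 4: Baire category.** Fix $Z_0\in U$. Let $\mathcal X_0$ be the set of $\mathcal O$-valued fields $Z_0+W$, where $W$ is a test field supported in $\Omega$. Its weak $L^2$ closure $\mathcal X$ is compact and metrizable. It consists of solutions of (3) with $u$ Lipschitz.

A field in $\mathcal X_0$ has compact range in $\mathcal O$, and (4) is an open condition on $Z$. So for given $\varepsilon$, finitely many test fields serve the whole range, with a uniform margin. Add rescaled copies of them on those cubes of a fine grid that lie in $\Omega$. Test fields have mean zero, so the resulting fields converge weakly to the original one as the mesh tends to zero. Consequently every element of $\mathcal X$ is a weak limit of fields $Z_i\in\mathcal X_0$ with $\int_\Omega d(Z_i)\to0$.

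The identity map from $\mathcal X$ to $L^2$ with the strong topology is a pointwise limit of continuous maps, namely mollifications. It is therefore continuous at a residual set of points. At each such point $d(Z)=0$ a.e.

For a fixed ball in $\Omega$, the fields that are constant on it form a closed subset of $\mathcal X$. This subset has empty interior, because a small test field supported in the ball can be added to any element of $\mathcal X_0$. Removing these sets for a countable base of balls completes the proof. ∎

## 4. Two elementary splittings

In Sections 4–6, $(m,n)$ is $(2,3)$ or $(3,2)$, and $r=m+1$. We write $e_1,\dots,e_r$ for the standard basis of $\mathbb R^r$.

Let $\xi_1,\dots,\xi_m$ be the standard basis of $\mathbb R^m$ and let $\xi_r=-\xi_1-\dots-\xi_m$. If $n=3$, let $v_1,v_2,v_3$ be the standard basis of $\mathbb R^3$. If $n=2$, let $v_k=(\cos\frac{k\pi}4,\sin\frac{k\pi}4)$ for $1\le k\le4$. Define
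$$
C_k=v_k\otimes\xi_k,\qquad X(a)=\sum_ka_kC_k,\qquad L=X(\mathbb R^r),
$$
$$
\gamma:\mathbb M\to\mathbb R^r,\quad\gamma_k(Y)=\langle Y,C_k\rangle=v_k\cdot Y\xi_k,\qquad \mathcal D_k=\{D\in\mathbb M:D\xi_k=0\}.
$$

**Lemma 4.**

(a) *$\mathcal D_k\cap\ker\gamma$ is a line $\mathbb RF_k$, and $\gamma(\mathcal D_k)=e_k^\perp$. The $C_k$ are linearly independent, and the $F_k$ span $\ker\gamma$.*

(b) *The matrix $N_k=C_k^TF_k$ satisfies $N_k\xi_k=0$. For $l\ne k$, the vector $N_k\xi_l$ is a nonzero multiple of $\xi_k$.*

(c) *The identity and the spaces $C_k^T\mathcal D_k$ together span $\mathbb R^{m\times m}$.*

*Proof.* A matrix $D$ is determined by the vectors $y_l=D\xi_l$, which are subject only to $\sum y_l=0$. It lies in $\mathcal D_k\cap\ker\gamma$ exactly when $y_k=0$ and $y_l\perp v_l$ for all $l$.

For $n=3$, the two remaining vectors are opposite multiples of $v_k$. For $n=2$, the three remaining vectors lie on three distinct lines and sum to zero. In both cases the solution is unique up to a factor, and a nonzero solution has $v_k\cdot y_l\ne0$ for every $l\ne k$. Since $N_k\xi_l=(v_k\cdot y_l)\xi_k$, this proves (b).

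As $\dim\mathcal D_k=n(m-1)=r$, we get $\gamma(\mathcal D_k)=e_k^\perp$. Thus $\gamma$ is onto, the $C_k$ are independent, and $\dim\ker\gamma=6-r$. For $n=3$, the three $F_k$ have images $\mathbb Rv_k$ and are independent. For $n=2$, the matrices $F_1,F_2$ are independent because $F_1\xi_1=0\ne F_2\xi_1$. This proves (a).

Finally, $C_k^T\mathcal D_k=\xi_k\otimes\xi_k^\perp$. If $G$ is orthogonal to all these spaces, every $\xi_k$ is an eigenvector of $G^T$. Hence $G$ is a multiple of $I$, which proves (c). ∎

We use the following nonlinear coordinates on $\mathbb S$:
$$
[X,Y,\Gamma]:=(X,\ Y,\ X^TY+\Gamma).
$$
In view of (1), the state associated with a jet $(X,Y,c)$ is $[X,Y,-cI]$.

**Lemma 5 (exit).** *Let $Z=[X,Y,\Gamma]$ satisfy $\Gamma\xi_k=-H\xi_k$. Take any $p\in\mathbb R^n$, $D\in\mathcal D_k$ and $t>0$, and put $c=H-p\cdot Y\xi_k$. Then $Z$ splits into*
$$
A=[X-p\otimes\xi_k,\ Y-D,\ -cI]
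$$
*and*
$$
Z'=\big[X+t\,p\otimes\xi_k,\ \ Y+tD,\ \ (1+t)\Gamma+tcI-t(1+t)(p\otimes\xi_k)^TD\big].
$$

*Proof.* The third component of $Z-A$ is $\Gamma+cI+X^TD+(p\otimes\xi_k)^T(Y-D)$. It maps $\xi_k$ to $(-H+c+p\cdot Y\xi_k)\xi_k=0$, so $Z-A\in\Lambda$. Expanding the product $X^TY$ at $Z'$ shows that $Z'=Z+t(Z-A)$. ∎

The next lemma achieves the hypothesis of Lemma 5 starting from any state, with an arbitrarily small change in $X$ and no change in $\gamma(Y)$.

**Lemma 6 (preparation).** *Fix a state $[X,Y,\Gamma]$, an index $k$, and $h>0$. Let $H_\sigma$ be real numbers indexed by $\sigma=(\sigma_l)_{l\ne k}\in\{\pm1\}^m$, with mean $\bar H$. Define $(\rho_l)_{l\neq k}$ by*
$$
h\sum_{l\ne k}\rho_lN_l\xi_k=(\Gamma+\bar HI)\xi_k. \tag{5}
$$
*Then $[X,Y,\Gamma]$ is the root of a tree with terminal nodes*
$$
\Big[X+h\sum_{l\ne k}\sigma_lC_l,\ \ Y+\sum_{l\ne k}\sigma_l\rho_lF_l,\ \ \Gamma_\sigma\Big],\qquad\Gamma_\sigma=\Gamma-h\sum_{l\ne k}\rho_lN_l+E_\sigma,
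$$
*and $\Gamma_\sigma\xi_k=-H_\sigma\xi_k$. Each $E_\sigma$ is a fixed linear function of $h\gamma(Y)$ and of the numbers $H_{\sigma'}-\bar H$.*

*Proof.* By Lemma 4(b), the vectors $N_l\xi_k$ with $l\ne k$ form a basis. So (5) has a unique solution.

By averaging over one sign at a time, write $H_\sigma=\bar H+\sum_{l\ne k}\sigma_ld_l$, where $d_l$ depends only on the signs with index less than $l$. Treat the indices $l\ne k$ in increasing order. At stage $l$, split the current state $[\tilde X,\tilde Y,\tilde\Gamma]$ into
$$
[\tilde X\pm hC_l,\ \ \tilde Y\pm\rho_lF_l,\ \ \tilde\Gamma-h\rho_lN_l\pm E],
$$
where
$$
E\xi_l=-h\gamma_l(Y)\xi_l,\qquad E\xi_k=-d_l\xi_k,\qquad E=0\text{ on }\{\xi_k,\xi_l\}^\perp.
$$
In the linear coordinates of $\mathbb S$, the children differ from their parent by
$$
\pm\big(hC_l,\ \ \rho_lF_l,\ \ E+hC_l^T\tilde Y+\rho_l\tilde X^TF_l\big).
$$
Since $\gamma(\tilde Y)=\gamma(Y)$, the last two entries annihilate $\xi_l$. So this vector lies in $\Lambda$. After the last stage, (5) gives $\Gamma_\sigma\xi_k=-(\bar H+\sum\sigma_ld_l)\xi_k$. ∎

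## 5. A reduced control system

Let $\mathcal N=\operatorname{span}\{N_1,\dots,N_r\}$ and
$$
\mathbb B=\mathbb R^r\times\mathbb R^r\times(\mathbb R^{m\times m}/\mathcal N).
$$
States with $X\in L$ have a projection to $\mathbb B$:
$$
\pi[X(a),Y,\Gamma]=(a,\ \gamma(Y),\ \Gamma\bmod\mathcal N).
$$
Fix linear right inverses $D_k:e_k^\perp\to\mathcal D_k$ of $\gamma$.

On $\mathbb R^r$ we use the space $\mathcal Q_0$ of forms $q(X(a))$, where $q$ is a linear combination of $2\times2$ minors. It is spanned by the forms
$$
\sum_{k<l}\omega(v_k,v_l)\,\omega'(\xi_k,\xi_l)\,a_ka_l \tag{6}
$$
with $\omega,\omega'$ alternating and bilinear. These forms vanish on the coordinate axes. So by (2), every $\varphi$ in the corresponding class $\mathcal P$ has $\partial_k^2\varphi\ge2\kappa$.

Fix such a $\varphi$. For $b=(a,g,G)\in\mathbb B$ and a direction $k$, there is a unique *contact point* $a^*\in a+\mathbb Re_k$ with $\partial_k\varphi(a^*)=g_k$. It depends smoothly on $(a,g)$. Put
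$$
\alpha=a_k-a_k^*,\qquad\Delta=g-\nabla\varphi(a^*)\in e_k^\perp,\qquad c=\varphi(a^*), \tag{7}
$$
and, for $t>-1$,
$$
\Phi_k^t(b)=\big(a+t\alpha e_k,\ \ g+t\Delta,\ \ (1+t)G+tcI-t(1+t)\alpha\,C_k^TD_k(\Delta)\big). \tag{8}
$$
Along this curve $a^*$ is fixed, while $\alpha$ and $\Delta$ are multiplied by $1+t$. It follows that $\Phi_k^t$ is the flow at time $\log(1+t)$ of the vector field
$$
V_k(b)=\big(\alpha e_k,\ \ \Delta,\ \ G+cI-\alpha\,C_k^TD_k(\Delta)\big). \tag{9}
$$

An *arc* of direction $l$ is a trajectory of $V_l$ of positive duration. We say that it *ends at rest for $k$* if, at its endpoint $(a,g,G)$:

* $g_k=\partial_k\varphi(a)$;
* the Hessian of $\varphi$ is a constant multiple of the identity near $a$;
* the arc's vector $\Delta$ has $\Delta_k\ne0$.

In that case $l\ne k$, and $g_k-\partial_k\varphi(a)$ has nonzero derivative along the arc at its endpoint.

**Proposition 7.** *There are $\varphi\in\mathcal P$, a point $b_0\in\mathbb B$ and a neighbourhood $\mathcal W$ of $b_0$ with the following property. Every $b\in\mathcal W$ is joined to $b_0$ by a finite chain of arcs. The first two arcs have different directions. Among the later arcs there are $r$ distinct marked ones, and the $k$-th marked arc ends at rest for $k$.*

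*Proof.* **Step 1: a closed orbit.** Let $J(a_1,\dots,a_r)=(-a_r,a_1,\dots,a_{r-1})$. This map is orthogonal and has order $2r$.

We have $X(Ja)=PX(a)S^T$. Here $S$ permutes the $\xi_k$ cyclically, and $P$ is the linear map with $Pv_k=v_{k+1}$ for $k<r$ and $Pv_r=-v_1$. Hence $\mathcal Q_0$ is $J$-invariant.

Choose
$$
\begin{array}{lll}
r=3:& g^0=(1,0,-1),& q(a)=-a_1a_2-2a_1a_3,\\[2pt]
r=4:& g^0=(3,4,-6,-3),& q(a)=-24\,(a_2a_3-\sqrt2\,a_2a_4+a_3a_4).
\end{array}
$$
Both forms belong to $\mathcal Q_0$. For $r=3$, formula (6) gives every product $a_ka_l$ with $k\neq l$. For $r=4$, take $\omega=\det$ and $\omega'$ a multiple of $\det(\xi_1,\cdot,\cdot)$.

For $i$ modulo $2r$, set
$$
a^i=J^i(1,\dots,1),\quad g^i=J^ig^0,\quad\hat a^i=2a^i-a^{i+1},\quad\hat g^i=2g^i-g^{i+1}.
$$
Then $\hat a^0=(3,1,\dots,1)$, and $\hat g^0$ is $(1,-1,-2)$ or $(3,5,-16,0)$ respectively. With $z^i=(\hat a^i-\hat a^0)/2$ we compute:

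| $i$ | $z^i$ for $r=3$ | $\hat g^0\cdot z^i+q(z^i)$ | $z^i$ for $r=4$ | $\hat g^0\cdot z^i+q(z^i)$ |
|---|---|---|---|---|
| 1 | $(-2,1,0)$ | $-1$ | $(-2,1,0,0)$ | $-1$ |
| 2 | $(-2,-1,1)$ | $-1$ | $(-2,-1,1,0)$ | $-3$ |
| 3 | $(-3,-1,-1)$ | $-9$ | $(-2,-1,-1,1)$ | $5-24\sqrt2$ |
| 4 | $(-1,-2,-1)$ | $-1$ | $(-3,-1,-1,-1)$ | $24\sqrt2-46$ |
| 5 | $(-1,0,-2)$ | $-1$ | $(-1,-2,-1,-1)$ | $48\sqrt2-69$ |
| 6 | | | $(-1,0,-2,-1)$ | $-19$ |
| 7 | | | $(-1,0,0,-2)$ | $-3$ |

All values are negative. So the jets $(\hat a^i,\hat g^i,0)$ are compatible, with the forms $\frac12q\circ J^{-i}$. By Lemma 1, some $\varphi\in\mathcal P$ has these jets.

For $k\equiv i+1\pmod r$ we have $\hat a^i\in a^i+\mathbb Re_k$ and $\hat g_k^i=g_k^i$. Thus $\hat a^i$ is the contact point of $(a^i,g^i)$ in direction $k$, and $\Phi_k^1$ takes $(a^i,g^i)$ to $(a^{i+1},g^{i+1})$. We call these $2r$ arcs the *edges*.

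After all the edges, $G$ has been replaced by $4^rG$ plus a constant. This affine map has a fixed point. We obtain a closed orbit $b(s)$, $0\le s\le s_*$, parametrized by flow time. It depends only on the jets at the $\hat a^i$, and its $a$-component lies in the cube $[-1,1]^r$.

**Step 2: rest points.** On the two edges of direction $k$, the numbers $\alpha$ are nonzero and have opposite signs. Since $\partial_k^2\varphi>0$, the same is true of $g_k-\partial_k\varphi(a)$.

Add to $\varphi$ a small compactly supported function that is linear near the cube and vanishes near the $\hat a^i$. We can choose it so that no $g_k-\partial_k\varphi(a)$ vanishes at a corner of the orbit. Then for each $k$ this function has a zero in the interior of an edge whose direction is not $k$. Fix one such zero and call it the $k$-th *rest point*.

At that point $\Delta_k\ne0$. Indeed, on edge $i$ the vector $\Delta$ is a positive multiple of $J^i(g^1-g^0)$, and $g^1-g^0$ is $(0,1,1)$ or $(0,-1,10,-3)$.

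Let $\mathcal S\subset\mathbb R^r$ consist of the $\hat a^i$ and the $a$-components of the rest points. Apply Lemma 1 to the jets of $\varphi$ on $\mathcal S$. We obtain $\varphi_0\in\mathcal P$ with the same jets and with Hessian $\lambda\,\mathrm{Id}$ near $\mathcal S$.

**Step 3: enough controls.** Consider all $\varphi\in\mathcal P$ that agree with $\varphi_0$ near $\mathcal S$. Let $\Pi_s$ be the differential at $b(s)$ of the composition of flows that follows the orbit from time $s$ to time $s_*$. It is invertible, continuous in $s$, and the same for all these $\varphi$.

Choose $\varphi$ to maximize the dimension of
$$
\Sigma=\operatorname{span}\{\Pi_sV_k(b(s)):\ 0\le s\le s_*,\ 1\le k\le r\}.
$$
Choose a basis $\Pi_{s_j}V_{k_j}(b(s_j))$ of $\Sigma$. By continuity, we may take the $s_j$ distinct and different from the times of the corners and rest points.

We claim that $\Sigma=\mathbb B$. Let $\ell$ be a linear functional that vanishes on $\Sigma$. Take $b(s)=(a,g,G)$ on an edge of direction $l$, and let $k\ne l$. The contact point in direction $k$ has $a_l^*=a_l$, which is strictly monotone in $s$. So for all but finitely many $s$ on that edge, $a^*$ is neither in $\mathcal S$ nor one of the contact points used in the basis.

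Fix such an $s$, and let $(\alpha',\Delta',c')\in\mathbb R\times e_k^\perp\times\mathbb R$ be close to the data (7). Add to $\varphi$ a small affine function multiplied by a fixed cutoff near $a^*$, so that the new function has value $c'$ and gradient $g-\Delta'$ at $a-\alpha'e_k$.

The new function is admissible and has the same basis vectors. By maximality it has the same $\Sigma$. Therefore
$$
\ell\,\Pi_s\big(\alpha'e_k,\ \ \Delta',\ \ G+c'I-\alpha'C_k^TD_k(\Delta')\big)=0
$$
for an open set of $(\alpha',\Delta',c')$. Comparing coefficients in this polynomial identity, we see that $\ell\,\Pi_s$ annihilates
$$
(e_k,0,0),\quad(0,\Delta',0),\quad(0,0,I),\quad(0,0,C_k^TD_k(\Delta'))\qquad\text{for all }\Delta'\in e_k^\perp.
$$
By continuity this holds on the whole closed edge, for every $k\ne l$. At the corner between the first two edges it therefore holds for every $k$. By Lemma 4(a) and (c), these vectors span $\mathbb B$. Hence $\ell=0$, and the claim follows.

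**Step 4: making the controls two-sided.** Put
$$
\varphi_\omega(a)=\varphi(a)+\sum_i\chi_i(a)\,\omega^i\cdot a.
$$
Here the $\omega^i\in\mathbb R^r$ are small, $\chi_i=1$ near $\hat a^i$, and the cutoffs $\chi_i$ have disjoint supports that miss the cube.

Starting at $b$, follow the flows of $\varphi_\omega$ with the directions and durations of the closed orbit, and insert $\Phi_{k_j}^{\tau_j}$ at each time $s_j$. Let $\mathcal E(b,\tau,\omega)$ be the endpoint. This map is smooth and $\mathcal E(b(0),0,0)=b(0)$. By Step 3, $\partial_\tau\mathcal E$ is invertible at $(b(0),0,0)$.

The map $(b,\omega)\mapsto\mathcal E(b,0,\omega)-b$ is a submersion at $(b(0),0)$, for the following two reasons.

* Changing the initial $G$ by $G'$ changes its value by $(0,0,(4^r-1)G')$.
* Let edge $i$ have direction $k$, and fix its starting point. Since the Hessian near $\hat a^i$ is $\lambda\,\mathrm{Id}$, the parameter $\omega^i$ changes the $(a,g)$-displacement along this edge by $(\lambda^{-1}\omega_k^ie_k,\ \omega_k^ie_k-\omega^i)$. Choosing the $\omega^i$ successively, we can prescribe the change of each displacement in $\mathbb Re_k\times e_k^\perp$. The dependence on $\omega$ is affine, and these spaces span $\mathbb R^{2r}$.

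By the implicit function theorem, there is $(b_0,\tau^0,\omega)$ arbitrarily close to $(b(0),0,0)$ with all $\tau_j^0>0$ and $\mathcal E(b_0,\tau^0,\omega)=b_0$. Replace $\varphi$ by $\varphi_\omega$. The derivative $\partial_\tau\mathcal E$ is still invertible. So every $b$ near $b_0$ satisfies $\mathcal E(b,\tau,\omega)=b_0$ for some $\tau$ with positive entries.

This gives a chain from $b$ to $b_0$. Merge consecutive arcs of equal direction, so that the first two directions differ.

The zeros in Step 2 are transversal, so they persist on the new closed orbit through $b_0$. Append $r$ laps of that orbit to the chain. In the $k$-th lap, cut the arc containing the $k$-th rest point at that point, and mark the piece that ends there. ∎

## 6. Construction of the trees

**Proposition 8.** *For $(m,n)=(2,3)$ and $(3,2)$ there are compatible jets $(X_j,Y_j,c_j)$ on $\mathbb M$ such that the family $[X_j,Y_j,-c_jI]$ is self-reproducing.*

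*Proof.* Take $\varphi,b_0,\mathcal W$ from Proposition 7. We choose parameters in the order $\eta,\delta,M,\varepsilon$.

**Step 1: the open set and the roots.** Fix a state $[X_0,Y_0,\Gamma_0]$ with $X_0\in L$ and projection $b_0$. Using rank-one matrices, complete each of the following to a basis:

* the matrices $C_1,\dots,C_r$, in the space of the variable $X$;
* a basis of $\ker\gamma$ chosen among the $F_k$, in the space of the variable $Y$;
* a basis of $\mathcal N$ chosen among the $N_k$, in the space of the variable $\Gamma$.

Let $x$ be the coordinates of $X-X_0$ along the $C_k$, and $y$ its other coordinates. Let $w$ be the coordinates of $(Y-Y_0,\Gamma-\Gamma_0)$ along the $F_k$ and $N_k$, and $z$ its other coordinates.

Then $(x,y,z,w)$ are global coordinates on $\mathbb S$. On $\{y=0\}$, the projection $\pi$ does not depend on $w$ and is an affine bijection in $(x,z)$. Using maximum norms, put
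$$
U=\{|x|<\eta^2,\ |y|<\varepsilon,\ |z|<\eta,\ |w|<M\},\qquad M\ge1.
$$
The roots $Z_\nu$, indexed by sign vectors $\nu$, are the states with
$$
x_i=\pm\eta^2,\qquad y_i=\pm\varepsilon,\qquad z_i=\pm2\eta,\qquad w_i=\pm2M.
$$

If $C$ has rank one and $D,E$ have nontrivial kernels, then
$$
t\mapsto[X+tC,\,Y,\,\Gamma-t\langle Y,C\rangle I],\qquad t\mapsto[X,\,Y+tD,\,\Gamma],\qquad t\mapsto[X,\,Y,\,\Gamma+tE]
$$
are straight lines in $\mathbb S$ with directions in $\Lambda$.

Starting from a point of $U$, use lines of the first kind to split each coordinate of $x$ and $y$ into its two extreme values. The numbers $\langle Y,C_k\rangle$ do not depend on $w$. So $\Gamma$ changes by $O(\eta^2+M\varepsilon)$, with a constant independent of the parameters.

If $\eta$ is small and $\varepsilon\le\eta^2/M$, we still have $|z|<2\eta$ and $|w|<2M$. Lines of the other two kinds then split $z$ and $w$ into their extreme values. Hence $U\subset\{Z_\nu\}^{lc}$.

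Let $Z_\nu^0$ be $Z_\nu$ with $y$ replaced by $0$. Let $\bar Z_\nu$ be $Z_\nu$ with both $y$ and $w$ replaced by $0$. Fix $\eta$ so small that, in addition, $\pi\bar Z_\nu\in\mathcal W$ for every $\nu$. We construct trees first from $\bar Z_\nu$, then from $Z_\nu^0$, and finally from $Z_\nu$.

**Step 2: reference trees.** For each $\nu$, take a chain from $\pi\bar Z_\nu$ to $b_0$ given by Proposition 7. Record its arcs as a list of instructions $(k,t)$, meaning $\Phi_k^t$. Immediately after the $k$-th marked arc, insert the instruction $(k,\delta)$, called the $k$-th *rest instruction*.

An instruction $(k,t)$ is executed at a node with projection $(a,g,G)$ as follows.

1. Choose $h\in(0,\delta)$ and put $a_\sigma=a+h\sum_{l\ne k}\sigma_le_l$. Let $a_\sigma^*,\alpha_\sigma,\Delta_\sigma,c_\sigma$ be the contact point and the data (7) of $(a_\sigma,g)$ in direction $k$.
2. Apply Lemma 6 with $H_\sigma=c_\sigma+\alpha_\sigma g_k$.
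3. At each resulting node, apply Lemma 5 with $p=\alpha_\sigma v_k$, $D=D_k(\Delta_\sigma)$ and parameter $t$.

The nodes $A$ from Lemma 5 are exits. At each node $Z'$ we execute the next instruction. When the list is exhausted, the nodes $Z'$ are returns.

The exits have the form
$$
[X(a_\sigma^*),\ Y,\ -\varphi(a_\sigma^*)I]\qquad\text{with }\gamma(Y)=\nabla\varphi(a_\sigma^*). \tag{10}
$$
By (8), the continuing nodes have projections
$$
\Phi_k^t(a_\sigma,\ g,\ G+E_\sigma). \tag{11}
$$
Here $E_\sigma$ depends only on $a,g,h$, and it is $O(\delta)$ because $H_\sigma-\bar H=O(h)$. The lists have fixed finite lengths. So on every branch the projections stay within $O(\delta)$ of the original chain.

We make two adjustments.

First, in the instruction of the $k$-th marked arc, change $t$ separately on each branch so that the continuing node satisfies $g_k=\partial_k\varphi(a)$ exactly. By transversality the required change is $O(\delta)$. Near this point $\partial_k\varphi$ depends only on $a_k$. Hence in the rest instruction that follows, $\partial_k\varphi(a_\sigma)=g_k$. Thus
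$$
\alpha_\sigma=0\ \text{ and }\ p=0\qquad\text{in every rest instruction.} \tag{12}
$$

Second, choose the numbers $h$ one node at a time so that the contact points of all exits, in all the trees, are distinct. This is possible because for $l\ne k$ the $l$-th coordinate of $a_\sigma^*$ is $a_l+\sigma_lh$. These points differ from one another, and only finitely many values of $h$ can reproduce an earlier contact point.

Fix $\delta$ so small that all returns have $|x|<\eta^2$ and $|z|<\eta$. They also have $y=0$. These trees do not depend on $M$. Now fix $M\ge1$ so that all their returns have $|w|<M$.

**Step 3: removing the large coordinates.** Run the same construction from $Z_\nu^0$, with the same choices of $h$ and $t$. By (11), the projections and contact points are unchanged. Bars will denote the corresponding nodes of the reference tree. We have
$$
X=\bar X,\qquad Y-\bar Y\in\ker\gamma,\qquad\Gamma-\bar\Gamma=\sum_l\mu_lN_l.
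$$

A preparation in direction $k$ changes $\Gamma-\bar\Gamma$ only by a combination of the $N_l$ with $l\ne k$. Afterwards $(\Gamma-\bar\Gamma)\xi_k=0$. By Lemma 4(b), the preparation therefore sets $\mu_l=0$ for $l\ne k$ and keeps $\mu_k$. Lemma 5 then multiplies $\Gamma-\bar\Gamma$ by $1+t$.

The first two instructions have different directions, so $\Gamma=\bar\Gamma$ after them. At each continuing node at that stage, write $Y-\bar Y=\sum\beta_kF_k$.

From then on, (5) gives the same $\rho_l$ in both trees, so the difference $Y-\bar Y$ is inherited unchanged. In the $k$-th rest instruction below that node, replace $D$ by $D-t^{-1}\beta_kF_k\in\mathcal D_k$. This removes $\beta_kF_k$ from the continuing $Y$. By (12), it changes neither $X$ nor $\Gamma$. It also preserves (10).

After all the rest instructions, $Y=\bar Y$. We have obtained trees rooted at the $Z_\nu^0$ with **exactly the same returns** as the reference trees.

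Their exits have the form (10), with distinct contact points. Their jets are compatible on $\mathbb M$. Indeed, for an exit with contact point $a^*$ and any $a'\in\mathbb R^r$,
$$
\langle Y,X(a')-X(a^*)\rangle=\nabla\varphi(a^*)\cdot(a'-a^*).
$$
The required inequalities thus follow from (2), since each form in $\mathcal Q_0$ is the restriction of a combination of minors.

**Step 4: removing the coordinates transverse to $L$.** The states $Z_\nu$ and $Z_\nu^0$ have the same $Y$ and $\Gamma$. Their $X$-components differ by $\varepsilon\sum_kp_k\otimes\xi_k$, for some $p_k\in\mathbb R^n$ depending on $\nu$ but not on $\varepsilon$.

Repeat the tree of Step 3 from $Z_\nu$. Keep the numerical values of all the parameters $h,H_\sigma,p,D,t$, with one exception: in the $k$-th rest instruction, use $p=-\varepsilon p_k/t$. The numbers $\rho_l$ and $c$ and the matrices $E_\sigma$ are again determined by Lemmas 5 and 6. This is legitimate because neither lemma requires $X\in L$.

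Every path from the root to a return passes through each rest instruction exactly once. So all returns have $y=0$.

The formulas in the two lemmas are continuous in the state and in $p$. As $\varepsilon\to0$, every node therefore converges to its counterpart in Step 3. For small $\varepsilon$, all returns lie in $U$, and the jets of the exits remain compatible.

Each exit has the form $[X,Y,-cI]$, and its sibling is not an exit. Together with Step 1, this proves the proposition. ∎

## 7. Proofs of Theorems A, B and C

**The case $m+n=5$.** Take the jets from Proposition 8 and write $B_j=X_j^TY_j-c_jI$. Adding a common constant to the $c_j$ only translates the family $(X_j,Y_j,B_j)$. By Lemmas 1 and 2, we may therefore assume that these are jets both of a positive $f$ as in Theorem A and of $\Psi\circ T$, with $\Psi$ as in Theorem B.

Proposition 3 gives a solution $(\nabla u,Y,B)$ of (3) with values in $\{(X_j,Y_j,B_j)\}$. Hence $u$ solves (1) for both integrands.

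The $X_j$ are distinct, so $\nabla u$ is not a.e. constant on any ball. Since $\nabla u$ takes finitely many values, $u$ is not $C^1$ on any ball. This proves Theorem A.

Next apply Proposition 3 to
$$
A_j'=\big(X_j,\ (1+j/q)Y_j,\ (1+j/q)B_j\big),
$$
where $q$ is a large integer. For the resulting map $u$, put $\theta=q+j$ on $\{\nabla u=X_j\}$. Then $\theta$ is not a.e. constant on any ball. With $F=\Psi\circ T$, we have
$$
\operatorname{div}\big(\theta F'(\nabla u)\big)=0,\qquad\operatorname{div}\Big(\theta\big(\nabla u^TF'(\nabla u)-F(\nabla u)I\big)\Big)=0. \tag{13}
$$
The first map satisfies (13) with $\theta=1$.

We check that (13) makes the graph, with multiplicity $\theta$, $\Psi$-stationary (see also [DDKT, HT]). Let $V\in C_c^1(\Omega\times\mathbb R^n;\mathbb R^{m+n})$ and write $V(x,u(x))=(\phi(x),\psi(x))$. The maps $\phi,\psi$ are Lipschitz and compactly supported in $\Omega$. By the area formula, the image of the varifold under $\mathrm{id}+tV$ has energy
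$$
\int_\Omega\theta\,\det(I+t\nabla\phi)\,F\big((\nabla u+t\nabla\psi)(I+t\nabla\phi)^{-1}\big)\,dx.
$$
Its derivative at $t=0$ is
$$
\int_\Omega\theta\,\langle F'(\nabla u),\nabla\psi\rangle-\theta\,\big\langle\nabla u^TF'(\nabla u)-F(\nabla u)I,\nabla\phi\big\rangle\,dx,
$$
which vanishes by (13).

If a Lipschitz graph is a $C^1$ submanifold near a point, its tangent planes project isomorphically onto $\mathbb R^m$, so the map is $C^1$ there. This proves Theorem B.

A $C^1$-small perturbation of the integrand changes $Y_j$ and $c_j$ only slightly. Proposition 3 applies to the perturbed states, and the same arguments prove Theorem C.

**Higher dimensions.** Choose $(m_0,n_0)\in\{(2,3),(3,2)\}$ with $m_0\le m$ and $n_0\le n$. Pad the matrices $X_j,Y_j$ for $(m_0,n_0)$ with zeros. The padded jets are compatible, using the same minors. After adding a constant to the $c_j$, Lemmas 1 and 2 give $f$ and $\Psi$ in dimensions $(m,n)$.

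Take either pair $(u,\theta)$ constructed above, on a ball of $\mathbb R^{m_0}$ that contains the projection of $\Omega$. Set $\tilde u(x',x'')=(u(x'),0)$ and $\tilde\theta(x',x'')=\theta(x')$.

The first field in (13) is then the old field padded with zeros. The second is block diagonal. Its blocks are the old field and $-\theta c_jI_{m-m_0}$ on $\{\nabla u=X_j\}$. Neither field depends on $x''$, so both are divergence free. Theorems A and B follow as before. ∎
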